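\documentclass{amsart}

\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red,urlcolor=black]{hyperref}

\numberwithin{equation}{section}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}}%
 {\end{rep@theorem}}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newreptheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newreptheorem{cor}{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}_{\mathbb{C}}}
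\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Pbar}{\overline{P}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Cusp types of complex hyperbolic manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the cusps of a finite-volume complex hyperbolic manifold constrain one another, whether or not the manifold is arithmetic. The abelian varieties at the cusps have complex multiplication and share a reflex field, and in complex dimension at most four they are all isogenous. This yields obstructions to cusp types that hold in every commensurability class. As applications, we find in each dimension $n\geq 2$ two infranilmanifolds, both cusp cross-sections of arithmetic manifolds, that never occur in the same complex hyperbolic $n$-manifold. We also determine exactly which sets of Nil 3-manifolds occur in a common commensurability class of complex hyperbolic surfaces.
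\end{abstract}
\maketitle

\section{Introduction}
\label{s:introduction}
Every compact flat manifold is a cusp cross-section of some real hyperbolic manifold \cite{LR02,McR09}. McCoy and Sell determined which arithmetic commensurability classes contain a given one, and found pairs of flat manifolds that never occur together in a quasi-arithmetic manifold \cite{MS24,MS25}. The cusp cross-sections of complex hyperbolic manifolds are infranilmanifolds modelled on a Heisenberg group. McReynolds characterized those that occur in arithmetic manifolds \cite{McR04}. Paupert and Sell sorted them by arithmetic commensurability class in complex dimension two, and asked in which complex hyperbolic manifolds a given infranilmanifold can occur \cite[Question~1(b)]{PS24}.

The restrictions on commensurability classes in these papers come from a form, defined over $\Q$ or over an imaginary quadratic field, that is shared by all the cusps. A non-arithmetic manifold need not have such a form. Indeed, the real hyperbolic hybrids of Gromov and Piatetski-Shapiro \cite{GPS88} are built from pieces with inequivalent forms. Non-arithmetic cusped complex hyperbolic manifolds exist as well \cite{DM86,DPP21,Der20}, and no classification of them is known. Apart from restrictions of signature type, such as those of \cite{Kam07} for one-cusped surfaces, we know of no earlier result that ties their cusps together.

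Our main theorem does this for all lattices. Throughout, $n\geq 2$. Each cusp of a lattice in $\Isom(\Hyp^n)$ determines an abelian variety $A=\C^{n-1}/\Lambda$ up to isogeny (see Section~\ref{s:mflds}). It is the divisor added at that cusp in the toroidal compactification of a finite cover. Let $P\subset \Lambda\otimes\C$ be the $i$-eigenspace of the complex structure. The group $\Aut(\C)$ of field automorphisms acts on $\Lambda\otimes\C$ through the second factor, and we put
\[
\delta_A(\sigma)=\dim (P\cap \sigma P)\qquad\text{for $\sigma\in\Aut(\C)$.}
\]
Let $K(A)$ be the field of definition of $P$. When $A$ has complex multiplication, $K(A)$ is its reflex field.

\newcommand{\thmmain}{Let $A$ and $A'$ be the abelian varieties at two cusps of a lattice in $\Isom(\Hyp^n)$. Then
\begin{enumerate}[(i)]
\item $A$ and $A'$ have complex multiplication,
\item $\delta_A=\delta_{A'}$ and $K(A)=K(A')$, and
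\item if $n\leq 4$, then $A$ and $A'$ are isogenous.
\end{enumerate}}
\begin{theorem}\label{thm:main}
\thmmain
\end{theorem}

Part (iii) covers every dimension in which non-arithmetic lattices are known. By (ii), the function $\delta=\delta_A$ and the number field $K=K(A)$ depend only on the commensurability class. We call $K$ the \emph{cusp field} of the class. The reason that $\delta$ does not depend on the cusp is that it computes a global invariant.

\newcommand{\thmsignature}{Let $\Gamma\leq SU(n,1)$ be a neat non-uniform lattice. For every $\sigma\in\Aut(\C)$, the Galois conjugate $\sigma(\Gamma)$ preserves a Hermitian form of signature $(\delta(\sigma)+1,\,n-\delta(\sigma))$.}
\begin{theorem}\label{thm:signature}
\thmsignature
\end{theorem}

The cusp field can often be read off from the topology of one cusp. An infranilmanifold $B$ has a holonomy character $\chi_B$, well defined up to complex conjugation (see Section~\ref{s:infranil}). We say that $B$ is \emph{rigid} if $\chi_B$ and $\overline{\chi}_B$ have no irreducible constituent in common.

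\newcommand{\thmobstruction}{If $B$ is a cusp cross-section in a commensurability class of complex hyperbolic manifolds with cusp field $K$, then $\Q(\chi_B)\subseteq K$. If $B$ is rigid, then $\Q(\chi_B)=K$.}
\begin{theorem}\label{thm:obstruction}
\thmobstruction
\end{theorem}

This gives a complex hyperbolic counterpart of the incompatible pairs of McCoy and Sell, with no arithmetic hypothesis on the ambient manifold.

\newcommand{\corpairs}{For every $n\geq 2$ there are two infranilmanifolds, each a cusp cross-section of an arithmetic complex hyperbolic $n$-manifold, that do not both occur in any one commensurability class of complex hyperbolic manifolds. For every $k$ there is a dimension $n$ with $k$ such infranilmanifolds, no two of which occur in the same class.}
\begin{cor}\label{cor:pairs}
\corpairs
\end{cor}

If a single cusp looks arithmetic, then so do all the others.

\newcommand{\thmquadratic}{Let $\Gamma\leq PU(n,1)$ be a non-uniform lattice with cusp field $K$. The following are equivalent:
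\begin{enumerate}[(i)]
\item the abelian variety at some cusp is isogenous to a power of an elliptic curve;
\item the forms in Theorem~\ref{thm:signature} all have signature $(n,1)$ or $(1,n)$;
\item $K$ is an imaginary quadratic field.
\end{enumerate}
When they hold, the abelian variety at every cusp is isogenous to $(\C/\calO_K)^{n-1}$. If in addition $\Gamma$ is torsion-free, then every cusp cross-section of $\Gamma\backslash\Hyp^n$ is a cusp cross-section of an arithmetic manifold defined over $K$.}
\begin{theorem}\label{thm:quadratic}
\thmquadratic
\end{theorem}

For surfaces we obtain a complete answer. The names of the Nil manifolds are those of \cite{PS24}.

\newcommand{\corsurfaces}{The elliptic curves at the cusps of a complex hyperbolic surface are isogenous and have complex multiplication. A set of compact Nil 3-manifolds occurs as cusp cross-sections within one commensurability class of complex hyperbolic surfaces if and only if it does not contain both a $\frac14$-twist manifold and a $\frac13$- or $\frac16$-twist manifold.}
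\begin{cor}\label{cor:surfaces}
\corsurfaces
\end{cor}

The proof starts from the fact that the Galois conjugates of a complex hyperbolic lattice underlie variations of Hodge structure. This goes back to Simpson \cite{Sim92} and Mochizuki \cite{Moc06}, and was applied to these lattices by Baldi and Ullmo \cite{BU23} and by Bader, Fisher, Miller and Stover \cite{BFMS23}. Kappes and M\"oller had earlier extracted commensurability invariants from such variations for the Deligne--Mostow lattices \cite{KM16}. We compute the limit of each variation at a cusp and compare the answers at different cusps. The function $\delta_A$ is, up to normalization, the one that Colmez attaches to a CM type \cite{Col93}. Theorem~\ref{thm:main}(i) on its own could also be approached through rigidity and the transcendence criterion of Schneider, Cohen and Shiga--Wolfart (see \cite{SW95}), but that route does not compare two cusps.

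Two questions are left open. We do not know whether Theorem~\ref{thm:main}(iii) holds for $n\geq 5$. We also do not exclude any \emph{single} infranilmanifold from all complex hyperbolic manifolds. McReynolds found examples for $n\geq3$ that occur in no arithmetic manifold \cite{McR04}. Theorem~\ref{thm:quadratic} shows only that a lattice in $PU(n,1)$ with such a cusp must have a Galois conjugate of real rank at least two.

\subsection*{Organization} Section~\ref{s:abelian} contains the linear algebra of $\delta_A$, and Section~\ref{s:infranil} treats infranilmanifolds and their holonomy characters. Section~\ref{s:mflds} describes the cusps of complex hyperbolic manifolds. Theorems~\ref{thm:main} and~\ref{thm:signature} are proved in Section~\ref{s:hodge}, and the remaining statements in Section~\ref{s:applications}.

\section{Generalities on abelian varieties}
\label{s:abelian}
Put $m=n-1$ and let $U=\C^m$, with its standard Hermitian form $\langle\,,\rangle$, linear in the first variable. Let $\Lambda\subset U$ be a lattice on which $\omega=\im\langle\,,\rangle$ takes values in a cyclic subgroup of $\R$. Then $A=U/\Lambda$ is an abelian variety. It has \emph{complex multiplication} if $\End(A)\otimes\Q$ contains a commutative semisimple algebra of dimension $2m$.

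Write $\Lambda_\Q=\Lambda\otimes\Q$ and $\Lambda_\C=\Lambda\otimes\C$. Multiplication by $i$ on $U=\Lambda\otimes\R$ extends to an operator $J$ on $\Lambda_\C$, with $i$-eigenspace $P$ and $(-i)$-eigenspace $\Pbar$. Both are Lagrangian for $\omega$. Define $\C$-linear maps
\[
\alpha:\Lambda_\C\to U,\qquad \beta:\Lambda_\C\to U^*
\]
by $\alpha(\lambda)=\lambda$ and $\beta(\lambda)=\langle\,\cdot\,,\lambda\rangle$ for $\lambda\in\Lambda$. Then
\begin{equation}\label{eq:kernels}
\ker\alpha=\Pbar,\qquad \ker\beta=P,
\end{equation}
and $(\alpha,\beta):\Lambda_\C\to U\oplus U^*$ is an isomorphism.

Let $\iota=-iJ$. For $\sigma\in\Aut(\C)$, the operator $\iota_\sigma=\sigma\iota\sigma^{-1}$ is the $\C$-linear involution equal to $1$ on $\sigma P$ and to $-1$ on $\sigma\Pbar$. We will use the following descent principle, which is seen by putting a basis in reduced echelon form. A subspace of the complexification of a rational vector space has a smallest field of definition, and $\sigma$ preserves the subspace if and only if $\sigma$ fixes that field pointwise. In particular, a subspace preserved by all of $\Aut(\C)$ is defined over $\Q$.

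The geometry will supply the condition
\begin{equation}\label{eq:split}
\Pbar=(\Pbar\cap\sigma P)\oplus(\Pbar\cap\sigma\Pbar)\qquad\text{for all $\sigma\in\Aut(\C)$.}
\end{equation}

\begin{prop}\label{prop:CM}
If $A$ satisfies \eqref{eq:split}, then the involutions $\iota_\sigma$ commute, $A$ has complex multiplication, and $K(A)$ is a number field determined by $\delta_A$.
\end{prop}
\begin{proof}
Condition \eqref{eq:split} says that every $\iota_\sigma$ preserves $\Pbar$. Let $c$ be complex conjugation. Then $\iota_{c\sigma}=c\iota_\sigma c^{-1}$ preserves $c\Pbar=P$, and $c\sigma$ ranges over all of $\Aut(\C)$. So every $\iota_\sigma$ preserves both $P$ and $\Pbar$, and hence commutes with $\iota$. Conjugating by $\Aut(\C)$ shows that any two of the $\iota_\sigma$ commute.

The algebra that they generate is commutative, semisimple and stable under $\Aut(\C)$. It is therefore $\calE\otimes\C$ for a commutative semisimple algebra $\calE\subset\End(\Lambda_\Q)$. Write $\Lambda_\Q=\bigoplus L_j$ as a sum of simple $\calE$-modules. Each $L_j$ is a line over a quotient field $E_j$ of $\calE$. The algebra $\prod E_j$ has dimension $2m$ and acts faithfully on $\Lambda_\Q$. It commutes with $\calE$ and hence with $J$, so $A$ has complex multiplication.

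The algebra $\calE\otimes\C$ contains only finitely many involutions. Thus $P$ has a finite orbit and $K(A)$ is a number field. It is the fixed field of $\{\sigma\mid \delta_A(\sigma)=m\}$.
\end{proof}

Assume \eqref{eq:split} for the rest of this section. Choose a basis $v_1,\dots,v_m$ of $P$ consisting of common eigenvectors of the $\iota_\sigma$, and let $x(\sigma)\in\{\pm1\}^m$ be the vector of eigenvalues of $\iota_\sigma$. Thus $x(1)=(1,\dots,1)$, and $\delta_A(\sigma)$ is the number of entries of $x(\sigma)$ equal to $1$. Since a multiple of $\omega$ is rational, every $\iota_\sigma$ sends $\omega$ to $-\omega$. So $\iota_\sigma$ has eigenvalues $-x(\sigma)$ on the $\omega$-dual basis $v_1^*,\dots,v_m^*$ of $\Pbar$. In particular,
\begin{equation}\label{eq:complement}
\dim(\Pbar\cap\sigma P)=m-\delta_A(\sigma).
\end{equation}

\begin{prop}\label{prop:isogeny}
Let $A$ and $A'$ have dimension $m\leq 3$ and satisfy \eqref{eq:split}. If $\delta_A=\delta_{A'}$, then $A$ and $A'$ are isogenous.
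\end{prop}
\begin{proof}
The trace of $\iota_\sigma\iota_\tau$ is an integer, so it is unchanged on conjugating by $\sigma^{-1}$. Hence
\[
x(\sigma)\cdot x(\tau)=\tfrac12\tr(\iota_\sigma\iota_\tau)=\tfrac12\tr(\iota\,\iota_{\sigma^{-1}\tau})=2\delta_A(\sigma^{-1}\tau)-m.
\]
The vectors $x(\sigma)$ for $A$ and $x'(\sigma)$ for $A'$ therefore have the same inner products. We claim that $x=x'$ after reordering the bases.

If every $x(\sigma)$ is $\pm x(1)$, then the inner product with $x(1)$ determines both $x(\sigma)$ and $x'(\sigma)$. This covers $m=1$. In the remaining case with $m=2$, choose $\tau$ with $x(\tau)\cdot x(1)=0$ and reorder so that $x(\tau)=x'(\tau)=(1,-1)$. Each vector is then determined by its inner products with $(1,1)$ and $(1,-1)$.

For $m=3$, let $y_j$ be the sign vector whose only negative entry is the $j$th. Every sign vector is $\pm x(1)$ or $\pm y_j$, and its inner product with $x(1)$ determines both the sign and which of the two shapes occurs. Two vectors of the second shape have the same index $j$ exactly when their inner product is $\pm3$. So matching the index of $x(\sigma)$ with that of $x'(\sigma)$ gives a well-defined injection on the indices that occur. Extending it to a permutation proves the claim.

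The isomorphism $\Lambda_\C\to\Lambda'_\C$ that matches the bases $v_j,v_j^*$ now intertwines $\iota_\sigma$ with $\iota'_\sigma$ for every $\sigma$. The space of all such intertwiners is stable under $\Aut(\C)$, so it is defined over $\Q$. As it has an invertible element, it has an invertible rational element. That element intertwines $J$ and $J'$, so a multiple of it is an isogeny.
\end{proof}

\begin{prop}\label{prop:quadratic}
Suppose that $A$ satisfies \eqref{eq:split}. The following are equivalent:
\begin{enumerate}[(i)]
\item $A$ is isogenous to a power of an elliptic curve;
\item $\delta_A$ takes only the values $0$ and $m$;
\item $K=K(A)$ is imaginary quadratic.
\end{enumerate}
In this case $\Lambda_\Q$ is a $K$-subspace of $U$ with $\Lambda_\Q\otimes_K\C=U$, and $A$ is isogenous to $(\C/\calO_K)^m$.
\end{prop}
\begin{proof}
By \eqref{eq:complement}, statement (ii) says that $\sigma P\in\{P,\Pbar\}$ for every $\sigma$. Since $cP=\Pbar\neq P$, this is equivalent to (iii).

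If (i) holds, then $\iota$ and $\iota_\sigma$ are sums of $m$ copies of two commuting non-scalar involutions of a plane. These agree up to sign, which gives (ii).

Suppose that $K=\Q(\sqrt{-D})$. The operator $\sqrt{-D}\,\iota$ is fixed by $\Aut(\C)$, so it preserves $\Lambda_\Q$. It acts on $U$ as the scalar $\sqrt{-D}$. Thus $\Lambda_\Q$ is a $K$-subspace of dimension $m$ that spans $U$, and a $K$-basis of it gives an isogeny with $(\C/\calO_K)^m$.
\end{proof}

\section{Infranilmanifolds}
\label{s:infranil}
Let $V=\C e\oplus U\oplus\C f$. Extend the Hermitian form of $U$ to $V$ by declaring $e$ and $f$ to be isotropic and orthogonal to $U$, with $\langle e,f\rangle=1$. This form has signature $(n,1)$. For $v\in U$ and $t\in\R$, define an isometry $T(v,t)$ of $V$ by
\begin{equation}\label{eq:translation}
e\mapsto e,\qquad u\mapsto u-\langle u,v\rangle e\quad(u\in U),\qquad f\mapsto f+v+\bigl(it-\tfrac12|v|^2\bigr)e.
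\end{equation}
These isometries form the Heisenberg group $\calN$, in which
\begin{align}
T(v,t)T(v',t')&=T(v+v',\,t+t'+\im\langle v,v'\rangle),\label{eq:law}\\
T(x,s)T(v,t)T(x,s)^{-1}&=T(v,\,t+2\im\langle x,v\rangle).\label{eq:conjugation}
\end{align}
For $g\in U(m)$, let $R_g$ fix $e$ and $f$ and act as $g$ on $U$. Then $R_gT(v,t)R_g^{-1}=T(gv,t)$. Let $C$ be the group of automorphisms of $\calN$ generated by $U(m)$ and the involution $T(v,t)\mapsto T(\overline v,-t)$.

In this paper an \emph{infranilmanifold} is a quotient $B=\Pi\backslash\calN$, where $\Pi\leq\calN\rtimes C$ is discrete, cocompact and torsion-free. For any discrete cocompact $\Pi\leq\calN\rtimes C$, the subgroup $\Delta=\Pi\cap\calN$ is a lattice in $\calN$, has finite index in $\Pi$, and is the maximal nilpotent normal subgroup of $\Pi$ \cite{Aus60,Dek96}. The center $Z$ of $\Delta$ is generated by $T(0,t_0)$ for some $t_0>0$, and $\Lambda=\Delta/Z$ is a lattice in $U$. By \eqref{eq:conjugation}, the commutator pairing on $\Lambda$ is $2\omega/t_0$, which is therefore integral. So $\Pi$ determines an abelian variety $A=U/\Lambda$ as in Section~\ref{s:abelian}.

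Let $H$ be the quotient by $\Delta$ of the centralizer of $Z$ in $\Pi$. This centralizer is $\Pi\cap(\calN\rtimes U(m))$, so $H$ is a finite subgroup of $U(m)$ preserving $\Lambda$.

\begin{defn}[Holonomy character]
The \emph{holonomy character} $\chi_B$ is the character of $H$ acting on $U$, or equivalently on $P$. The field generated by its values is denoted $\Q(\chi_B)$.
\end{defn}

\begin{lemma}\label{lem:topological}
The character $\chi_B$ is determined up to complex conjugation by the group $\pi_1(B)$. In particular, $\Q(\chi_B)$ and the property of being rigid depend only on $\pi_1(B)$.
\end{lemma}
\begin{proof}
The abstract group $\Pi$ determines $\Delta$, $Z$, $\Lambda$, $H$, the action of $H$ on $\Lambda$, and the commutator pairing up to sign. Fix the sign. The $H$-invariant complex structures on $\Lambda\otimes\R$ that are compatible with the pairing form the fixed set of a finite group of isometries of Siegel space. This set is connected, so the character of $H$ is constant on it. Changing the sign replaces $J$ by $-J$ and conjugates the character.
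\end{proof}

\begin{lemma}\label{lem:character_field}
We have $\Q(\chi_B)\subseteq K(A)$, with equality if $B$ is rigid.
\end{lemma}
\begin{proof}
The action of $H$ on $\Lambda_\C$ commutes with $\Aut(\C)$. So $\sigma P$ is $H$-invariant, with character $\sigma\chi_B$. If $\sigma P=P$, then $\sigma\chi_B=\chi_B$, which gives the inclusion.

The character of $\Lambda_\C$ is $\chi_B+\overline\chi_B$. If $B$ is rigid, then $P$ is the sum of the isotypic components of $\Lambda_\C$ belonging to the constituents of $\chi_B$. In that case $\sigma\chi_B=\chi_B$ implies $\sigma P=P$.
\end{proof}

\section{Complex hyperbolic manifolds}
\label{s:mflds}
Complex hyperbolic space $\Hyp^n$ is the space of negative lines in $V$. Sending $(w,z)$ to the line through $we+z+f$ identifies it with
\[
\{(w,z)\in\C\times U\mid \re w<-\tfrac12|z|^2\}.
\]
In these coordinates,
\begin{equation}\label{eq:action}
T(v,t)(w,z)=\bigl(w-\langle z,v\rangle-\tfrac12|v|^2+it,\ z+v\bigr).
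\end{equation}
The group $PU(n,1)$ of holomorphic isometries has index two in $\Isom(\Hyp^n)$. A \emph{complex hyperbolic manifold} is the quotient of $\Hyp^n$ by a torsion-free lattice in $\Isom(\Hyp^n)$. We allow antiholomorphic isometries, so that all Nil 3-manifolds can occur.

\subsection{Cusps}
Let $\Gamma\leq\Isom(\Hyp^n)$ be a lattice and let $\xi$ be a parabolic fixed point. After conjugating by an element of $SU(n,1)$, we may assume that $\xi=[e]$. The stabilizer $\Pi$ of $\xi$ is then a discrete cocompact subgroup of $\calN\rtimes C$ \cite{GR70}. If $\Gamma$ is torsion-free, the cusp cross-section is $\Pi\backslash\calN$. The abelian variety determined by $\Pi$ is the \emph{abelian variety at the cusp}.

A finite-index subgroup of $\Gamma$ has the same parabolic fixed points, and at each of them it has the same $\Lambda_\Q$. Passing to such a subgroup therefore changes neither the isogeny class of $A$, nor $\delta_A$, nor $K(A)$.

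Recall that a matrix group is \emph{neat} if the eigenvalues of each element generate a torsion-free group. The preimage of $\Gamma\cap PU(n,1)$ in $SU(n,1)$ is finitely generated, so it has a neat subgroup of finite index. In a neat lattice, every element fixing $[e]$ is unipotent, since it has a unipotent power. Thus the stabilizer of $[e]$ lies in $\calN$. The quotient of $\Hyp^n$ by a neat lattice is a smooth quasi-projective variety \cite{Mok12}.

\subsection{Arithmetic manifolds}
Let $K=\Q(\sqrt{-D})$ be imaginary quadratic. A \emph{$K$-structure} on $U$ is a $K$-subspace $U_K$ such that $U_K\otimes_K\C=U$ and $\langle\,,\rangle$ is $K$-valued on $U_K$. It gives a Hermitian space $V_K=Ke\oplus U_K\oplus Kf$. The unitary group of an $\calO_K$-lattice in $V_K$ projects to an arithmetic lattice in $PU(n,1)$, and manifolds in its commensurability class are said to be \emph{defined over $K$}. Let $G_K$ be the group of all elements $T(v,t)R_g$ with $v\in U_K$, $t\in\sqrt D\,\Q$ and $gU_K=U_K$. By \eqref{eq:translation}, it preserves $V_K$.

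We use the following consequence of McReynolds' separability theorems.

\begin{theorem}[\cite{McR04,McR09}]\label{thm:mcreynolds}
Let $\Gamma\leq PU(n,1)$ be an arithmetic lattice, and let $\Pi$ be a torsion-free subgroup of finite index in the stabilizer of a parabolic fixed point $\xi$. Then $\Gamma$ has a torsion-free subgroup of finite index in which the stabilizer of $\xi$ is $\Pi$. \qed
\end{theorem}

\begin{lemma}\label{lem:realization}
If $B=\Pi\backslash\calN$ is an infranilmanifold with $\Pi\leq G_K$, then $B$ is a cusp cross-section of an arithmetic manifold defined over $K$.
\end{lemma}
\begin{proof}
Fix a basis of $V_K$. Since $\Delta$ is finitely generated, \eqref{eq:translation} and \eqref{eq:law} show that its matrices have bounded denominators. The same holds for its finite extension $\Pi$. So $\Pi$ preserves an $\calO_K$-lattice in $V_K$. It embeds in the corresponding arithmetic lattice in $PU(n,1)$, and has finite index in the stabilizer of $[e]$ because it is cocompact in $\calN\rtimes C$. Now apply Theorem~\ref{thm:mcreynolds}.
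\end{proof}

\section{Variations of Hodge structure}
\label{s:hodge}
Throughout this section $\Gamma\leq SU(n,1)$ is a neat non-uniform lattice. For $\sigma\in\Aut(\C)$, let $\rho^\sigma:\Gamma\to SL(V)$ be obtained by applying $\sigma$ to matrix entries, in the basis formed by $e$, the standard basis of $U$, and $f$.

A \emph{polarized variation of Hodge structure} with monodromy $\rho:\Gamma\to GL(V)$ consists of a $\rho$-invariant non-degenerate Hermitian form $Q$ and a finite decreasing filtration $F^\bullet(x)$ of $V$, depending holomorphically on $x\in\Hyp^n$, such that
\begin{enumerate}[(a)]
\item $F^j(\gamma x)=\rho(\gamma)F^j(x)$ for all $\gamma\in\Gamma$;
\item (Griffiths transversality) the derivatives of a holomorphic section of $F^j$ lie in $F^{j-1}$; and
\item $Q$ is non-degenerate on each $F^j(x)$, and $(-1)^jQ$ is positive definite on $F^j(x)\cap F^{j+1}(x)^\perp$.
\end{enumerate}

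\subsection{Existence}
The next statement is known (compare \cite{BU23,BFMS23}). We recall how it follows from rigidity.

\begin{prop}\label{prop:existence}
Each $\rho^\sigma$ is the monodromy of a polarized variation of Hodge structure.
\end{prop}
\begin{proof}
Since $n\geq2$, we have $H^1(\Gamma,\mathfrak{su}(n,1))=0$ \cite{GR70}. Complexifying and applying $\sigma$ to cocycles gives $H^1(\Gamma,\mathrm{Ad}\,\rho^\sigma)=0$, with coefficients in $\mathfrak{sl}(V)$. The conjugacy class of the projectivization of $\rho^\sigma$ is therefore open in $\Hom(\Gamma,PGL(V))$ \cite{Wei64}. It is also closed, because the image is Zariski dense \cite{Ric88}.

Every complex linear representation of the fundamental group of a smooth quasi-projective variety can be deformed to the monodromy of a polarized variation of Hodge structure \cite[Theorem~10.5]{Moc06}. By the previous paragraph, such a deformation of $\rho^\sigma$ is conjugate to $\eta\otimes\rho^\sigma$ for a character $\eta$. It preserves a non-degenerate Hermitian form, so its determinant $\eta^{n+1}$ has absolute value one. Thus $\eta$ is unitary, and the same $F^\bullet$ and $Q$ define a variation with monodromy $\rho^\sigma$.
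\end{proof}

\subsection{The limit at a cusp}
Fix $\sigma$ and a variation $(F^\bullet,Q)$ with monodromy $\rho^\sigma$. Move a given cusp to $[e]$. This replaces $\rho^\sigma$ by an isomorphic representation and does not change the dimensions of the $F^j$. Let $\Delta\leq\calN$ be the stabilizer of $[e]$, and let $t_0$, $\Lambda$ and $A$ be as in Section~\ref{s:infranil}.

Let $\sigma$ act on $U$ and $U^*$ through coordinates, and put $\alpha^\sigma=\sigma\alpha\sigma^{-1}$ and $\beta^\sigma=\sigma\beta\sigma^{-1}$. These maps are $\C$-linear. By \eqref{eq:kernels},
\begin{equation}\label{eq:conjugate_kernels}
\ker\alpha^\sigma=\sigma\Pbar,\qquad\ker\beta^\sigma=\sigma P,
\end{equation}
and $(\alpha^\sigma,\beta^\sigma):\Lambda_\C\to U\oplus U^*$ is an isomorphism. If $\gamma=T(\lambda,t)\in\Delta$, then $\rho^\sigma(\gamma)$ fixes $e$ and acts by
\begin{equation}\label{eq:conjugate_translation}
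u\mapsto u-\beta^\sigma(\lambda)(u)\,e\quad(u\in U),\qquad f\mapsto f+\alpha^\sigma(\lambda)\mod\C e.
\end{equation}
Let $M=\rho^\sigma(T(0,t_0))-1$. It kills $e$ and $U$, and sends $f$ to a non-zero multiple of $e$. So $M^2=0$, and the weight filtration of $M$ is
\[
W_{-1}=\C e\ \subset\ W_0=\C e\oplus U\ \subset\ W_1=V.
\]
We identify its graded pieces $\Gr_{-1}$, $\Gr_0$ and $\Gr_1$ with $\C e$, $U$ and $\C f$.

Use $s=w/(it_0)$ as a coordinate in place of $w$. Then $T(0,t_0)$ acts by $s\mapsto s+1$, and the cusp lies at $\im s=+\infty$. The filtration $\exp(-sM)F^\bullet(s,z)$ is a holomorphic function of $q=e^{2\pi is}$ and $z$. We need the nilpotent orbit theorem and the existence of the limit mixed Hodge structure, in the following special case.

\begin{theorem}[{\cite[Theorems~4.12 and~6.16]{Sch73}, \cite{CKS86}}]\label{thm:schmid}
The filtration $\exp(-sM)F^\bullet(s,z)$ extends holomorphically over $q=0$. Its value $F_\infty^\bullet(z)$ there has the following properties.
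\begin{enumerate}[(i)]
\item The filtrations induced on $\Gr_{-1}$, $\Gr_0$ and $\Gr_1$ have dimensions independent of $z$.
\item $M$ maps $F_\infty^j\Gr_1$ isomorphically onto $F_\infty^{j-1}\Gr_{-1}$.
\item The filtration on $\Gr_0$ is a variation of Hodge structure in $z$, polarized by the form induced by $Q$. \qed
\end{enumerate}
\end{theorem}

The references treat real variations with unipotent monodromy. The statement above follows by applying them to $V\oplus\overline V$ and restricting to the first summand.

Griffiths transversality in the $z$-directions passes to $F^\bullet_\infty$ by continuity. By (i), it also holds for the filtrations induced on $W_0$ and $V/W_{-1}$, whose steps are holomorphic subbundles.

An element $\gamma=T(\lambda,t)\in\Delta$ acts by $(s,z)\mapsto(s+c_\gamma(z),z+\lambda)$, where $c_\gamma$ is read off from \eqref{eq:action}. Since $\rho^\sigma(\gamma)$ commutes with $M$, we obtain
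\[
F_\infty^\bullet(z+\lambda)=\exp(-c_\gamma(z)M)\,\rho^\sigma(\gamma)\,F^\bullet_\infty(z).
\]
The operator $M$ is zero on $W_0$ and on $V/W_{-1}$. Hence
\begin{equation}\label{eq:equivariance}
F_\infty^\bullet(z+\lambda)=\rho^\sigma(\gamma)F_\infty^\bullet(z)\qquad\text{on $W_0$ and on $V/W_{-1}$.}
\end{equation}
In particular, the variation on $\Gr_0=U$ descends to the compact variety $A$ with trivial monodromy. By the theorem of the fixed part \cite[Theorem~7.22]{Sch73}, it is constant. We denote this constant filtration by $F^\bullet U$.

\begin{prop}\label{prop:cusp_computation}
We have $\Pbar=(\Pbar\cap\sigma P)\oplus(\Pbar\cap\sigma\Pbar)$. Moreover, there is an integer $p$ such that
\[
F^{p-1}=V,\qquad \dim F^p=1+\dim(\Pbar\cap\sigma P),\qquad F^{p+1}=0.
\]
\end{prop}
\begin{proof}
Let $p$ be the largest integer with $F_\infty^p\Gr_1\neq0$. By Theorem~\ref{thm:schmid}(ii), we have $e\in F_\infty^{p-1}(z)$ and $e\notin F_\infty^p(z)$ for every $z$.

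We will use the following observation twice. Suppose that $\varphi$ is a holomorphic map from $U$ to a complex vector space, and that $\varphi(z+\lambda)-\varphi(z)$ is independent of $z$ for each $\lambda\in\Lambda$. Then the derivatives of $\varphi$ are periodic, hence constant. So $\varphi(z+\lambda)-\varphi(z)=\ell(\lambda)$, where $\ell=d\varphi$ is $\C$-linear on $U$.

First consider $V/W_{-1}=U\oplus\C f$. There is a unique holomorphic map $\varphi:U\to U/F^pU$ such that $f+\varphi(z)$ lies in the image of $F^p_\infty(z)$ modulo $F^pU$. By \eqref{eq:conjugate_translation} and \eqref{eq:equivariance},
\[
\varphi(z+\lambda)-\varphi(z)=\alpha^\sigma(\lambda)\mod F^pU.
\]
Thus $\alpha^\sigma\equiv\ell\circ\alpha$ modulo $F^pU$ on all of $\Lambda_\C$, where $\ell=d\varphi$. As $\alpha$ kills $\Pbar$, we get
\begin{equation}\label{eq:first}
\alpha^\sigma(\Pbar)\subseteq F^pU.
\end{equation}
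By transversality, $\ell$ takes values in $F^{p-1}U/F^pU$. On the other hand, $\ell$ is onto $U/F^pU$ because $\alpha^\sigma$ is onto $U$. Hence $F^{p-1}U=U$.

Next consider $W_0=\C e\oplus U$. Let $j\geq p$ and $u\in F^jU$. Since $e\notin F_\infty^j(z)$, there is a unique holomorphic function $\psi_u$ with $u+\psi_u(z)e\in F_\infty^j(z)$. By \eqref{eq:conjugate_translation} and \eqref{eq:equivariance},
\[
\psi_u(z+\lambda)-\psi_u(z)=-\beta^\sigma(\lambda)(u).
\]
So the functional $y\mapsto\beta^\sigma(y)(u)$ on $\Lambda_\C$ equals $-d\psi_u\circ\alpha$, and kills $\Pbar$. Taking $j=p$ gives
\begin{equation}\label{eq:second}
\beta^\sigma(\Pbar)\subseteq(F^pU)^0,
\end{equation}
where $(F^pU)^0\subseteq U^*$ is the annihilator. Taking $j=p+1$, transversality puts the derivatives of $\psi_u e$ in $F^p_\infty\cap\C e=0$. So $\psi_u$ is constant, and $\beta^\sigma(y)(u)=0$ for all $y$. As $\beta^\sigma$ is onto $U^*$, we get $u=0$. Hence $F^{p+1}U=0$.

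By \eqref{eq:first} and \eqref{eq:second}, the isomorphism $(\alpha^\sigma,\beta^\sigma)$ carries $\Pbar$ into $F^pU\oplus(F^pU)^0$. Both spaces have dimension $m$, so it carries one onto the other. By \eqref{eq:conjugate_kernels}, it carries $\sigma P$ onto $U\oplus0$ and $\sigma\Pbar$ onto $0\oplus U^*$. This gives the stated decomposition of $\Pbar$, and shows that $\dim F^pU=\dim(\Pbar\cap\sigma P)$.

Finally, $\dim F^j=\dim F^j_\infty$ is the sum of the dimensions of $F^j_\infty$ on the three graded pieces. For $j=p-1$, $p$ and $p+1$, these sums are $n+1$, $1+\dim F^pU$ and $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:signature}}

\begin{reptheorem}{thm:main}
\thmmain
\end{reptheorem}
\begin{proof}
By Section~\ref{s:mflds}, we may replace the lattice by a neat lattice $\Gamma\leq SU(n,1)$. For each $\sigma$, use Proposition~\ref{prop:existence} to fix one variation with monodromy $\rho^\sigma$. Proposition~\ref{prop:cusp_computation}, applied to every $\sigma$, shows that $A$ and $A'$ satisfy \eqref{eq:split}. Part (i) now follows from Proposition~\ref{prop:CM}.

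By Proposition~\ref{prop:cusp_computation} and \eqref{eq:complement}, the Hodge filtration for $\rho^\sigma$ has exactly one step other than $0$ and $V$, and its dimension is $n-\delta_A(\sigma)$. The same filtration, computed at the other cusp, has this step of dimension $n-\delta_{A'}(\sigma)$. So $\delta_A=\delta_{A'}$, and $K(A)=K(A')$ by Proposition~\ref{prop:CM}. This proves (ii). Part (iii) follows from Proposition~\ref{prop:isogeny}.
\end{proof}

\begin{reptheorem}{thm:signature}
\thmsignature
\end{reptheorem}
\begin{proof}
The polarization $Q$ is definite on $F^p$, which has dimension $n-\delta(\sigma)$. It is definite of the opposite sign on the orthogonal complement, which has dimension $\delta(\sigma)+1$. One of $\pm Q$ has the required signature.
\end{proof}

\section{Applications}
\label{s:applications}

\subsection{Obstructions from holonomy}
\begin{reptheorem}{thm:obstruction}
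\thmobstruction
\end{reptheorem}
\begin{proof}
Let $A$ be the abelian variety at a cusp with cross-section $B$. By Theorem~\ref{thm:main}, we have $K(A)=K$. Now apply Lemma~\ref{lem:topological} and Lemma~\ref{lem:character_field}.
\end{proof}

The next lemma supplies examples.

\begin{lemma}\label{lem:examples}
Let $K=\Q(\sqrt{-D})$ and let $U_K$ be a $K$-structure on $U$. Let $g\in U(m)$ preserve $U_K$ and have order $r>1$, and suppose that $g^j$ fixes no non-zero vector for $0<j<r$. Then some infranilmanifold with $H=\langle g\rangle$ is a cusp cross-section of an arithmetic manifold defined over $K$.
\end{lemma}
\begin{proof}
Choose a $g$-invariant lattice $\Lambda$ with $\Lambda_\Q=U_K$. The values of $\omega$ on $\Lambda$ generate a cyclic subgroup of $\sqrt D\,\Q$, which we write as $r\tau\Z$. By \eqref{eq:law},
\[
\Delta=\{T(\lambda,t)\mid\lambda\in\Lambda,\ t\in\tau\Z\}
\]
is a lattice in $\calN$. It is normalized by $\gamma=T(0,\tau/r)R_g$, and $\gamma^r\in\Delta$. So $\Pi=\langle\Delta,\gamma\rangle$ is a discrete cocompact subgroup of $\calN\rtimes C$. It lies in $G_K$ and has $H=\langle g\rangle$.

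By Lemma~\ref{lem:realization}, it remains to show that $\Pi$ is torsion-free. An element outside $\Delta$ has the form $T(\lambda,t+j\tau/r)R_g^j$ with $t\in\tau\Z$ and $0<j<r$. By \eqref{eq:law}, its $r$th power is
\[
T\Bigl(\sum_{a=0}^{r-1}g^{ja}\lambda,\ t'\Bigr)\qquad\text{with $t'\equiv j\tau \bmod r\tau\Z$.}
\]
Since $t'\neq0$, this is a non-trivial element of the torsion-free group $\calN$.
\end{proof}

\begin{repcor}{cor:pairs}
\corpairs
\end{repcor}
\begin{proof}
Apply Lemma~\ref{lem:examples} with $K=\Q(i)$, $U_K=K^m$ and $g$ the scalar $i$. This gives a rigid infranilmanifold $B_4$ with $\Q(\chi_{B_4})=\Q(i)$.

Now let $\ell\equiv3\bmod4$ be a prime and suppose that $m=a(\ell-1)/2$ for an integer $a$. Let $\zeta=e^{2\pi i/\ell}$, $L=\Q(\zeta)$ and $K=\Q(\sqrt{-\ell})\subset L$. Give $U_K=L^a$ the positive definite Hermitian form $\sum_j\tr_{L/K}(x_j\overline y_j)$, and let $g$ be multiplication by $\zeta$. The eigenvalues of $g$ on $U_K\otimes_K\C$ are the $\zeta^b$ with $b$ a quadratic residue modulo $\ell$, each with multiplicity $a$. Since $-1$ is not a residue, the resulting infranilmanifold $B_\ell$ is rigid. Its character is $K$-valued and not real, so $\Q(\chi_{B_\ell})=\Q(\sqrt{-\ell})$.

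By Theorem~\ref{thm:obstruction}, each of these manifolds determines the cusp field of any class in which it occurs, and the fields are all different. The pair $B_4,B_3$ exists for every $m\geq1$. For the last statement, choose $k$ primes $\ell\equiv3\bmod4$ and let $m$ be a common multiple of the numbers $(\ell-1)/2$.
\end{proof}

\subsection{Imaginary quadratic cusp fields}
\begin{reptheorem}{thm:quadratic}
\thmquadratic
\end{reptheorem}
\begin{proof}
The signature in Theorem~\ref{thm:signature} is $(n,1)$ or $(1,n)$ exactly when $\delta(\sigma)\in\{0,m\}$. So the equivalences and the statement about isogenies follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:quadratic}.

Suppose that $K=\Q(\sqrt{-D})$ and that $\Gamma$ is torsion-free. Let $\Pi\leq\calN\rtimes U(m)$ be the stabilizer of a cusp. By Lemma~\ref{lem:realization}, it suffices to conjugate $\Pi$ into a group of the form $G_K$.

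Conjugating by a dilation $T(v,t)\mapsto T(bv,b^2t)$, we may assume that $t_0=\sqrt D$. Then $\omega$ takes values in $\sqrt D\,\Q$ on $U_K:=\Lambda_\Q$, which is a $K$-subspace by Proposition~\ref{prop:quadratic}. The identity
\[
\re\langle u,v\rangle=\frac{\im\langle\sqrt{-D}\,u,v\rangle}{\sqrt D}
\]
shows that $U_K$ is a $K$-structure.

Choose elements $T(\lambda_j,t_j)\in\Delta$ lifting a basis of $\Lambda$. By \eqref{eq:conjugation} and the non-degeneracy of $\omega$, conjugating by a suitable $T(x,0)$ makes every $t_j$ zero. Then $\Delta\leq G_K$.

Let $\gamma=T(v,t)R_g\in\Pi$. The map $g$ preserves $\Lambda$, and hence $U_K$. Since $\gamma$ normalizes $\Delta$, formula \eqref{eq:conjugation} gives $\omega(v,\Lambda)\subseteq\sqrt D\,\Q$, so $v\in U_K$. Thus $\gamma=T(0,t)\gamma'$ with $\gamma'\in G_K$. Some power $\gamma^r$ with $r\geq1$ lies in $\Delta$, so $T(0,rt)\in G_K$. Hence $t\in\sqrt D\,\Q$ and $\gamma\in G_K$.
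\end{proof}

\begin{remark}
At a cusp of an arithmetic lattice defined over $K$, the space $\Lambda_\Q$ is a $K$-structure, so $K(A)=K$. By Theorem~\ref{thm:main}, no lattice contains finite-index subgroups of cusp groups of two arithmetic lattices defined over different imaginary quadratic fields, however these are positioned. So no complex analogue of the construction in \cite{GPS88} can combine cusps from two such fields.
\end{remark}

\subsection{Complex hyperbolic surfaces}
Compact Nil 3-manifolds fall into seven families \cite{Dek96,PS24}. The group $H$ has order $4$ for the $\frac14$-twist manifolds, order $3$ for the $\frac13$-twist manifolds and order $6$ for the $\frac16$-twist manifolds.

\begin{repcor}{cor:surfaces}
\corsurfaces
\end{repcor}
\begin{proof}
The first statement is the case $n=2$ of Theorem~\ref{thm:main}.

When $m=1$, the character $\chi_B$ is a faithful one-dimensional character of $H$. So $B$ is rigid whenever $|H|\geq3$. We have $\Q(\chi_B)=\Q(i)$ for a $\frac14$-twist manifold, and $\Q(\chi_B)=\Q(\sqrt{-3})$ for a $\frac13$- or $\frac16$-twist manifold. By Theorem~\ref{thm:obstruction}, no class contains one of each kind.

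For the converse we use \cite[Theorems~1 and~2]{PS24}. The members of the other four families occur in the class of every Picard modular group. Every $\frac14$-twist manifold occurs in the class defined over $\Q(i)$, and every $\frac13$- or $\frac16$-twist manifold occurs in the class defined over $\Q(\sqrt{-3})$. So one of these two classes contains any set that satisfies the stated condition.
\end{proof}

\end{document}
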